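\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\Nu}{N_\uparrow}
\newcommand{\Nd}{N_\downarrow}
\DeclareMathOperator{\re}{Re}

\title[Nodal domains of Coulombic ground states]{The two nodal domains conjecture for many-body Coulombic ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conjecture, going back to Ceperley, that the ground state of a many-electron system has exactly two nodal domains. For any numbers of electrons of either spin, we prove it for all atoms of sufficiently large nuclear charge, for an open dense set of molecules with point nuclei of positive real charges, and for an open dense set of external potentials. Moreover, the conjecture holds for all atoms and molecules simultaneously after the addition of one explicit smooth one-body potential, which may be arbitrarily weak and supported in an arbitrarily small ball. The main step is a local theorem: in the presence of this potential and of the electronic repulsion, the nodal hypersurface of a solution cannot cross itself.
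\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
The Pauli principle forces electronic ground states to change sign. Their nodal domains matter in practice: the fixed-node Monte Carlo method solves the Schr\"odinger equation in the nodal domains of a trial function, and it is exact when these are the true ones \cite{An,FMNR,CJL}.

The local behaviour of Coulombic wave functions has been studied in detail. Kato \cite{Ka} proved that they are locally Lipschitz. Their leading terms at coalescence points were found in \cite{HHS}, and Fournais, M.\ and T.\ Hoffmann-Ostenhof and S\o rensen \cite{FHHS} determined their analytic structure at two-particle coalescence points; see also \cite{FS,AMN}. Much less is known about their global shape. Ceperley \cite{Ce} showed that permutations of the electrons act transitively on the nodal domains of a ground state. This \emph{tiling theorem} still allows a number of domains that is factorial in the number of electrons. Numerically he found only two, for free fermions of equal spin in two and three dimensions.

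The \emph{two nodal domains conjecture} asserts that interacting electrons in three dimensions also have just two; see \cite{Br}. Mitas \cite{Mi} proved the corresponding statement for several non-interacting spin-polarized closed-shell models and for certain correlated trial functions. Beryllium was studied with accurate trial functions in \cite{BCR}. We know of no earlier proof for exact ground states of interacting Coulomb systems, except where symmetry alone decides the matter. The interaction cannot be ignored, since a product of a spin-up and a spin-down determinant, each with at least two electrons, has at least four nodal domains.

In this paper we prove the conjecture for all sufficiently highly charged ions and for generic molecules, with no restriction on the number of electrons.

Let $N=\Nu+\Nd$ with $\max\{\Nu,\Nd\}\ge2$, and write $\bx=(x_1,\dots,x_N)\in\R^{3N}$. The group $\Gamma=S_{\Nu}\times S_{\Nd}$ permutes electrons of equal spin. Its subgroup of even permutations is denoted by $\Gamma^+$. We consider
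\begin{equation}\label{H}
 H(v)=\sum_{j=1}^N\big(-\Delta_j+v(x_j)\big)+\sum_{i<j}\frac1{|x_i-x_j|}
\end{equation}
on the real $L^2$-functions that are \emph{antisymmetric}: $\psi(\sigma\bx)=(\operatorname{sgn}\sigma)\psi(\bx)$ for $\sigma\in\Gamma$. We call a real potential $v\in L^2(\R^3)+L^\infty(\R^3)$ \emph{admissible} if it is locally bounded outside a finite set. The main examples are the \emph{molecular} potentials
\begin{equation}\label{mol}
 v(x)=-\sum_{k=1}^K\frac{Z_k}{|x-R_k|}\,,\qquad Z_k>0\,.
\end{equation}
A \emph{ground state} is any eigenfunction at the bottom of the spectrum in this space; degeneracy is allowed. It is bounded and continuous \cite{Ka,Si}. Its \emph{nodal domains} are the connected components of $\{\psi\ne0\}$.

We start with atoms.

\begin{thm}\label{thm:atom}
For every $N$ there is $Z_0$ such that, for $Z\ge Z_0$, every ground state of $H(-Z/|x|)$ has exactly two nodal domains.
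\end{thm}

\begin{remark}
The limit $Z=\infty$ may have four domains. The proof shows that the Coulomb cusps at a four-electron coalescence point join them in pairs. The use of exchange paths and of an induction over shells goes back to \cite{Ce,Mi,BCR}.
\end{remark}

We turn to general molecules. Let $U\subset\R^3$ be a ball. We call a real smooth function $u$ \emph{lacunary in $U$} if, for every rational unit vector $\omega\in\R^3$ and every integer $l\ge3$, there are $\kappa>l$ and an entire function $p$, real on $\R^3$, such that
\begin{equation}\label{lac}
\begin{gathered}
 |p|\le\log\kappa\quad\text{on the complex $(\log\kappa)^{-1}$-neighbourhood of $U$},\\
 \big\|u-p-e^{-\sqrt\kappa}\cos(\kappa\,\omega\cdot x)\big\|_{C^l(\overline U)}<e^{-2\sqrt\kappa}.
\end{gathered}
\end{equation}
For example, let $\kappa_1=1$, $\kappa_{k+1}=e^{\kappa_k}$, and let the sequence $(\omega_k)$ take every rational unit vector as a value infinitely often. Then
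\begin{equation}\label{ustar}
 u_*(x)=\sum_{k\ge1}e^{-\sqrt{\kappa_k}}\cos(\kappa_k\,\omega_k\cdot x)
\end{equation}
is lacunary in every ball; take the partial sums for $p$. If $\chi\in C_0^\infty$ equals $1$ near $\overline U$, then $\chi u_*$ is lacunary in $U$. Lacunary functions form a dense $G_\delta$ set in $C^\infty(\overline U)$. Indeed, for fixed $\omega$ and $l$ the condition is open, and it holds for any polynomial plus $e^{-\sqrt\kappa}\cos(\kappa\,\omega\cdot x)$ with $\kappa$ large.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $u$ be bounded, smooth, and lacunary in a ball $U$. Let $v$ be admissible and real analytic in $U$ apart from finitely many points, for instance any molecular potential. Then for every real $\tau\ne0$ and all $\Nu,\Nd$, every ground state of $H(v+\tau u)$ has exactly two nodal domains.
\end{thm}

The potential $u$ is independent of the molecule and of $N$. Its support may be smaller than a nucleus. The theorem also has consequences for purely Coulombic Hamiltonians. Fix $\Nu,\Nd$. Let $\cV$ be the set of admissible $v$ for which the bottom of the spectrum of $H(v)$ is an isolated eigenvalue of finite multiplicity, with the norm of $L^2+L^\infty$. By Zhislin's theorem \cite{Zh} it contains the potentials \eqref{mol} with $\sum_kZ_k>N-1$. Let $\cV_2$ consist of those $v\in\cV$ all of whose ground states have exactly two nodal domains.

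\begin{thm}\label{thm:dense}
The set $\cV_2$ is open and dense in $\cV$. Any molecular potential in $\cV$ can be moved into $\cV_2$ by adding finitely many point nuclei, of arbitrarily small total charge, in any prescribed ball. In particular, $\cV_2$ contains an open dense subset of the molecular potentials in $\cV$.
\end{thm}

Both theorems rest on a local result, which involves no symmetry or spectral assumption. A \emph{crossing} of a smooth function $\psi$ is a non-empty smooth submanifold of codimension two on which $\psi$ and $\nabla\psi$ vanish. We allow any real, even interaction $w$ that is real analytic for $0<|x|<\operatorname{diam}U$ and has the following property: for distinct points $y_j\in U$ and vectors $\nu_j\in\R^3$,
\begin{equation}\label{W}
 \sum_j\nu_j\cdot\nabla w(x-y_j)\ \text{ is constant in $x$ only if all }\nu_j=0 .
\end{equation}
This holds if no directional derivative of $w$ is bounded near $0$. In particular it holds for $w=|x|^{-1}$.

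\begin{thm}\label{thm:local}
Let $u$ be lacunary in $U$, let $\tau\neq0$, and let $w$ satisfy \eqref{W}. Let $\Omega\subset U^N$, $N\ge2$, be a connected open set on which the $x_j$ are distinct and lie in an open set where $v$ is real analytic. Put
\begin{equation}\label{V}
 V(\bx)=\sum_j(v+\tau u)(x_j)+\sum_{i<j}w(x_i-x_j)-E ,\qquad E\in\R .
\end{equation}
Then no real solution $\psi\not\equiv0$ of $-\Delta\psi+V\psi=0$ in $\Omega$ has a crossing.
\end{thm}

\begin{remark}
Uhlenbeck \cite{Uh} proved that eigenfunctions of generic elliptic operators have regular nodal sets. Her perturbations are arbitrary functions on the whole space. Here only a function of three of the $3N$ variables is available, and the conclusion of Theorem~\ref{thm:local} is false for $w=0$, as product solutions show.
\end{remark}

\begin{remark}
Theorem~\ref{thm:local} and Proposition~\ref{prop:tree} below are local. Hence Theorem~\ref{thm:main} extends, with the same proof, to other Hamiltonians that satisfy \eqref{W} and the tiling theorem, such as those with Yukawa interaction or with the periodic Coulomb interaction on a torus. They also apply to excited states: under the hypotheses of Theorem~\ref{thm:main}, every eigenfunction has a nodal domain invariant under $\Gamma^+$.
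\end{remark}

\begin{remark}
We do not settle the conjecture for a prescribed neutral atom or molecule with $\tau=0$, and $Z_0$ is not effective. For such a system, Lemma~\ref{lem:tile} and Proposition~\ref{prop:tree} show that a ground state with more than two nodal domains must have a crossing in $U^N$ for \emph{every} ball $U$.
\end{remark}

\section{Proofs of the main theorems}

In this section we reduce the theorems to propositions that are proved in Sections~\ref{sec:tree}--\ref{sec:atom}.

For a nodal domain $D$ of an antisymmetric function, let $G(D)\subset\Gamma^+$ be its stabilizer. A permutation $\sigma$ belongs to $G(D)$ exactly when a point $\bx\in D$ can be joined to $\sigma\bx$ by a path on which $\psi\ne0$. Paths are compact, so we have the following \emph{persistence principle}. If $\psi_k\to\psi$ locally uniformly, then for large $k$ the function $\psi_k$ has a nodal domain $D_k$ with $G(D_k)\supset G(D)$. The same holds, for permutations of the remaining electrons, if $\psi$ is a limit of multiples of $\psi_k$ with some electrons frozen.

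We use the strong unique continuation theorem \cite{Ar}: a solution of $\Delta\psi=V\psi$ on a connected open set, with $V$ locally bounded, vanishes identically if it vanishes to infinite order at a point. In the next two lemmas the interaction in \eqref{H} may carry a coupling constant $\lambda\ge0$. The first is the tiling theorem \cite{Ce,CJL}.

\begin{lemma}\label{lem:tile}
If $v$ is admissible, then $\Gamma$ acts transitively on the nodal domains of any ground state. Hence the groups $G(D)$ are conjugate, and there are exactly two domains if and only if $G(D)=\Gamma^+$ for some $D$.
\end{lemma}

\begin{proof}
Let $O$ be the union of the images of one domain. Since $\psi$ is continuous, $1_O\psi$ belongs to $W^{1,2}$ and has gradient $1_O\nabla\psi$. It is antisymmetric. Testing the equation with it shows that it minimizes the energy, so it is a ground state. Thus $\psi-1_O\psi$ is a solution that vanishes on $O$. The potential is locally bounded outside finitely many affine subspaces of codimension three, whose complement is connected. By unique continuation, $\psi=1_O\psi$.
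\end{proof}

\begin{lemma}\label{lem:stab}
Let $v_k\to v$ in $L^2+L^\infty$ and $\lambda_k\to\lambda$. Suppose that for $(v,\lambda)$ the bottom of the spectrum is an isolated eigenvalue of finite multiplicity. Then the same is true for large $k$, and any sequence of normalized ground states $\psi_k$ has a subsequence converging uniformly to a ground state for $(v,\lambda)$.
\end{lemma}

\begin{proof}
The operators $H_k$ converge in the norm resolvent sense. This gives the first claim, and convergence in $L^2$ of a subsequence. The many-body potentials converge in the Kato class, so $e^{-H_k}\to e^{-H}$ in norm from $L^2$ to $L^\infty$ \cite[Section B.10]{Si}. Now use $\psi_k=e^{E_k}e^{-H_k}\psi_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:atom}}
After scaling, $v=-2/|x|$ and $\lambda=2/Z$. Suppose that there are $\lambda_k\downarrow0$ and normalized ground states $\psi_k$ with more than two nodal domains. By Lemma~\ref{lem:stab} we may assume that $\psi_k\to\psi_0$ uniformly, where
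\[
 0\ne\psi_0\in\cF_{\Nu}\otimes\cF_{\Nd}
\]
and $\cF_M$ is the ground state space of $M$ non-interacting electrons of equal spin.

Freeze the spin-down electrons so that $\psi_0$ does not vanish identically. By Proposition~\ref{prop:hyd} and persistence, for large $k$ some nodal domain of $\psi_k$ is invariant under the alternating group $A_{\Nu}$. This subgroup is normal in $\Gamma$, so by Lemma~\ref{lem:tile} it preserves every nodal domain. The same holds for $A_{\Nd}$. If $\min\{\Nu,\Nd\}\le1$, these groups generate $\Gamma^+$, a contradiction.

Otherwise, label the electrons so that $1,2$ have spin up and $3,4$ have spin down. It suffices to find a domain invariant under $(12)(34)$. By Lemma~\ref{lem:M} there is a point $\bx_*$, with $x_1=\dots=x_4\neq0$ and no other coalescence, at which
\begin{equation}\label{M0}
 \mathsf M_0=\tfrac14(\nabla_1-\nabla_2)\otimes(\nabla_3-\nabla_4)\psi_0\ne0 .
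\end{equation}
Proposition~\ref{prop:four}(a) gives matrices $\mathsf M_k$ such that, near $\bx_*$,
\[
 |\psi_k(\bx)-(x_1-x_2)\cdot\mathsf M_k(x_3-x_4)|\le C|\bx-\bx_*|^{5/2}
\]
with $C$ independent of $k$, and likewise for $\psi_0$ and $\mathsf M_0$. Uniform convergence then implies $\mathsf M_k\to\mathsf M_0$. So $\mathsf M_k\ne0$ for large $k$, and Proposition~\ref{prop:four}(b) gives the required domain.\qed

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:dense} and \ref{thm:local}}
For Theorem~\ref{thm:local}, suppose that $S$ is a crossing. Section~\ref{sec:cross} defines functions $b^{(j)}_k$, which describe the response of $\psi$ to a rapidly oscillating one-body potential. Proposition~\ref{prop:lac} shows that lacunarity forces all of them to vanish on $S$. Proposition~\ref{prop:alg} shows that \eqref{W} makes this impossible. This proves Theorem~\ref{thm:local}.

For Theorem~\ref{thm:main}, let $\Sigma$ be the set where two electrons coincide or an electron sits at one of the exceptional points of $v$ in $U$. A ground state $\psi$ is smooth in $U^N\setminus\Sigma$, and does not vanish identically there by unique continuation. It has no crossing there, by Theorem~\ref{thm:local}. Proposition~\ref{prop:tree} gives a nodal domain invariant under $\Gamma^+$, and Lemma~\ref{lem:tile} completes the proof.

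We turn to Theorem~\ref{thm:dense}. By Lemma~\ref{lem:stab}, persistence and Lemma~\ref{lem:tile}, both $\cV$ and $\cV_2$ are open among admissible potentials. For density, replace $v$ by $0$ on a small ball $U$, add $\tau u_*$ with $\tau\neq0$ small, and apply Theorem~\ref{thm:main}.

Now let $v\in\cV$ be molecular, and write $v_\mu=-\mu*|x|^{-1}$. Choose $u=\chi u_*$, lacunary in a ball $U$ and compactly supported in the prescribed ball. Choose a small smooth $\mu\ge0$, compactly supported in the prescribed ball and equal to a positive constant near $\operatorname{supp}\chi$. Then $v_\mu$ is real analytic in $U$. For small $\tau\ne0$ the density $\mu'=\mu+\tau\Delta u/4\pi$ is non-negative and has the same total charge as $\mu$. By Theorem~\ref{thm:main},
\[
 v+v_{\mu'}=v+v_\mu+\tau u\in\cV_2 .
\]
The map $R\mapsto|x-R|^{-1}$ is continuous into $L^2+L^\infty$. Hence $v_{\mu'}$ is a limit of Riemann sums, which are potentials of point nuclei with the same total charge. Since $\cV_2$ is open, the claim follows.\qed

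\section{The nodal graph}\label{sec:tree}

The proof below combines two familiar facts. Singular zeros lie in submanifolds of codimension two (see e.g.\ \cite{HHHN}), and a regular nodal set in a simply connected manifold defines a tree (see e.g.\ \cite{SW}).

\begin{prop}\label{prop:tree}
Let $U$ be a ball, and let $\Sigma\subset\R^{3N}$ be a $\Gamma$-invariant finite union of affine subspaces of codimension three. Let $\psi\not\equiv0$ be a real antisymmetric solution of $\Delta\psi=V\psi$ in $\Omega=U^N\setminus\Sigma$, with $V$ smooth. If $\psi$ has no crossing, then some component of $\{\bx\in\Omega:\psi(\bx)\ne0\}$ is invariant under $\Gamma^+$.
\end{prop}

\begin{proof}
Let $\mathcal S=\{\psi=\nabla\psi=0\}$. We first show that the open set $\Omega'=\Omega\setminus\mathcal S$ is connected and simply connected.

At a point of $\mathcal S$, the function $\psi$ vanishes to a finite order $m\ge2$. Its leading Taylor polynomial is harmonic, so it is not a multiple of a power of a linear form. Hence two derivatives of $\psi$ of order $m-1$ have independent gradients. The set of points of order $m$ is therefore locally contained in a submanifold of codimension two, and it is locally closed. Since there is no crossing, $\mathcal S\cup\Sigma$ is a countable union of compact sets $C$, each of which lies in a submanifold $S$ of codimension two and has empty interior in $S$.

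Let $\Pi$ be a two-dimensional subspace, and consider the projection $S\to\R^{3N}/\Pi$. The critical points in $C$ have a compact image of measure zero, by Sard's theorem. Elsewhere the projection is a local diffeomorphism. So the image of $C$ is meagre. By Baire's theorem, any finite union of triangles can be moved off $\mathcal S\cup\Sigma$ by an arbitrarily small translation. Apply this to a segment between two points of $\Omega'$, and to the cone over a polygonal loop in $\Omega'$. As $U^N$ is convex, the claim follows.

In $\Omega'$ the zero set of $\psi$ is a closed regular hypersurface. Form the graph whose vertices are the components of $\{\psi\neq0\}$ and whose edges are the components of this hypersurface. Each edge joins a positive and a negative vertex, and the graph is connected. A cycle in it would give a loop in $\Omega'$ that meets one component of the hypersurface exactly once, transversally. This is impossible, because intersection numbers modulo two are homotopy invariant. So the graph is a tree, possibly infinite.

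The group $\Gamma$ acts on this tree. The orbit of a vertex spans a finite invariant subtree, whose centre is an invariant vertex or an invariant edge. Odd permutations reverse the sign of $\psi$, so the centre is an edge. Even permutations preserve the sign, so they fix both of its ends.
\end{proof}

\section{Crossings and oscillating potentials}\label{sec:cross}

In this section $\cL=-\Delta+V$ with $V$ from \eqref{V}, $\cL\psi=0$, $\psi\not\equiv0$, and $S$ is a crossing. After shrinking $S$, the order of vanishing of $\psi$ is a constant $m\ge2$ on $S$. All derivatives of order less than $m$ then vanish on $S$. So the leading Taylor polynomial at a point of $S$ depends only on the normal component. Being harmonic, it equals
\begin{equation}\label{lead}
 \re(c\,\zeta^m),\qquad c\ne0,
\end{equation}
where $\zeta$ is a complex coordinate on the normal plane.

For an electron $j$ and $\omega\in\R^3$, put $\p=2\omega\cdot\nabla_j$. Define $b_k=b_k^{(j)}(\bx,\omega)$ by
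\begin{equation}\label{rec}
 b_{-1}=0,\qquad b_0=\psi,\qquad b_k=\p b_{k-1}+|\omega|^2\cL b_{k-2}\quad(k\ge1).
\end{equation}
Each $b_k$ is a homogeneous polynomial of degree $k$ in $\omega$. For $|\omega|=1$, conjugating $\cL$ by $e^{i\kappa\omega\cdot x_j}$ gives $\kappa^2-i\kappa\p+\cL$. Therefore
\begin{equation}\label{wkb}
 \cL\Big(e^{i\kappa\omega\cdot x_j}\sum_{k=0}^{K}i^k\kappa^{-k-2}b_k\Big)
 =e^{i\kappa\omega\cdot x_j}\big(\psi+O(\kappa^{-K-1})\big),
\end{equation}
where the error is locally $O(\kappa^{-K-1})$ in every $C^l$-norm.

\subsection{The role of the interaction}
Below, ``divisible'' means divisible by the irreducible polynomial $|\omega|^2$.

\begin{lemma}\label{lem:null}
Let $f$ be smooth and $k\ge1$. If $k\geq2$, assume that $\p^{k-1}f=0$ on $S$ for all $\omega$. If the polynomial $\omega\mapsto\p^kf(\bx)$ is divisible at a point $\bx\in S$, then it is zero.
\end{lemma}

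\begin{proof}
For $k=1$, compare degrees. Let $k\ge2$. Since $S$ has codimension two, it has a tangent vector at $\bx$ whose only non-zero component is some $e\in\R^3$ in the $j$th place. Then
\[
 e\cdot\nabla_\omega\,\p^kf=2k\,e\cdot\nabla_j\,\p^{k-1}f=0\quad\text{at }\bx .
\]
So the polynomial is constant on each complex line $\omega+te$. Every such line meets the cone $\omega\cdot\omega=0$, because $e\cdot e\ne0$.
\end{proof}

\begin{prop}\label{prop:alg}
If $w$ satisfies \eqref{W}, the functions $b_k^{(j)}$ cannot all vanish on $S\times\R^3$.
\end{prop}

\begin{proof}
Suppose that they do. By \eqref{rec}, $b_k-\p^k\psi$ is divisible. Lemma~\ref{lem:null} and induction give
\begin{equation}\label{pure}
 \p^k\psi=0\quad\text{on $S$, for all $k$, $j$ and $\omega$}.
\end{equation}

We first determine the shape of $S$. After relabelling and shrinking $S$, we may assume that at each of its points some normal vector has a non-zero first component. From now on $j=1$, and we write $\bx=(x_1,\bx')$. By \eqref{pure}, $\nabla\p^k\psi$ is normal to $S$ and its first component vanishes. By \eqref{lead}, $\nabla\p^{m-1}\psi\ne0$ whenever $(\omega,0)$ is not tangent to $S$. Thus the normal vectors with vanishing first component form exactly a line. By the constant rank theorem, the projection $\bx\mapsto\bx'$ maps a small piece of $S$ onto a hypersurface in $\R^{3N-3}$. Let $\nu(\bx')=(\nu_2,\dots,\nu_N)$ be its unit normal, extended smoothly to a neighbourhood. On this piece of $S$,
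\begin{equation}\label{mu}
 \nabla\p^k\psi=\mu_k\,(0,\nu),
\end{equation}
where $\mu_k$ is a polynomial in $\omega$. We have $\mu_k=0$ for $k<m-1$. The normal components of the vectors $(\omega,0)$ fill a line, so by \eqref{lead} $\mu_{m-1}$ is a non-zero multiple of a power of a linear form. In particular it is not divisible.

Next we find the first term of $b_k$ that survives \eqref{pure}. Write $b_k=\sum_p|\omega|^{2p}b_{k,p}$, where $b_{k,p}$ is the sum of all words in $p$ letters $\cL$ and $k-2p$ letters $\p$, applied to $\psi$. Then $b_{k,0}=\p^k\psi$ and, for $p\ge1$,
\[
 b_{k,p}=\sum_{a=0}^{k-2}\p^{k-2-a}\cL\,b_{a,p-1}.
\]
Call an expression \emph{pure} if it is a combination of the $\p^a\psi$ with smooth coefficients. Pure expressions vanish on $S$ and are preserved by $\p$. From $\cL\psi=0$ we get
\[
 \cL\p^a\psi=-\sum_{i=1}^a\binom ai\p^iV\,\p^{a-i}\psi,
\]
and hence
\[
 \cL(\p^iV\,\p^a\psi)=-2\nabla\p^iV\cdot\nabla\p^a\psi+\text{pure}.
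\]
Leibniz' rule now gives
\begin{align*}
 b_{k,1}&=-\sum_{i=1}^{k-2}\alpha_{k,i}\,\p^iV\,\p^{k-2-i}\psi,\\
 b_{k,2}&=\sum_{i=1}^{k-4}\beta_{k,i}\,\nabla\p^iV\cdot\nabla\p^{k-4-i}\psi+\text{pure},
\end{align*}
with constants $\alpha_{k,i},\beta_{k,i}>0$; in each sum all contributions have the same sign. On $S$ we have $b_k=b_{k,0}=b_{k,1}=0$, so $b_{k,2}$ is divisible. Put $f=\nu(\bx')\cdot\nabla_{\bx'}V$. By \eqref{mu},
\[
 \sum_{i=1}^{k-3-m}\beta_{k,i}\,\mu_{k-4-i}\,\p^if
\]
is divisible at every point of $S$.

Take $k=m+3+i$ for $i=1,2,\dots$ in turn. If the derivatives $\p^{i'}f$ with $1\le i'<i$ vanish on $S$, then $\mu_{m-1}\p^if$ is divisible. Hence so is $\p^if$, and Lemma~\ref{lem:null} shows that it vanishes on $S$. Thus all $x_1$-derivatives of $f$ of positive order vanish on $S$. But for fixed $\bx'$,
\[
 f(x_1,\bx')=\text{const}-\sum_{j\ge2}\nu_j\cdot\nabla w(x_1-x_j).
\]
The right side is real analytic in $x_1$ on the connected set $U\setminus\{x_2,\dots,x_N\}$, so it is constant. By \eqref{W}, $\nu=0$. This is a contradiction.
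\end{proof}

\subsection{The role of lacunarity}
We compare $\psi$ with a solution for the analytic part $p$ of the potential. Along $S$ that solution has a critical value that is analytic and yet oscillates with frequency $\kappa$. We show that it has too many zeros.

\begin{prop}\label{prop:lac}
If $u$ is lacunary in $U$ and $\tau\ne0$, then all $b_k^{(j)}$ vanish on $S\times\R^3$.
\end{prop}

\begin{proof}
Otherwise, let $n$ be the least index for which some $b_n^{(j)}$ does not vanish identically there. Choose $\bx_0\in S$ at which one of the polynomials $b_n^{(j)}(\bx_0,\cdot)$ is non-zero. Choose a unit tangent vector $\mathbf e=(e_1,\dots,e_N)$ at $\bx_0$ with $e_j\ne0$ and $e_i\ne\pm e_j$ for $i\ne j$. This is possible because each excluded subspace has codimension three. Since rational points are dense in the sphere, we can choose a rational unit vector $\omega$ such that
\begin{itemize}
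\item the numbers $\theta_j=\omega\cdot e_j$ have distinct non-zero absolute values;
\item the numbers $B_j=b_n^{(j)}(\bx_0,\omega)$ are not all zero.
\end{itemize}
We let $\kappa\to\infty$ along a sequence given by \eqref{lac} with $l\to\infty$, and put $\varepsilon=e^{-\sqrt\kappa}$. All constants are independent of $\kappa$.

\smallskip\noindent\emph{Step 1: a solution with analytic potential.}
Let $V_\kappa$ be $V$ with $u$ replaced by $p$. Then
\[
 V-V_\kappa=\tau\varepsilon\sum_j\cos(\kappa\,\omega\cdot x_j)+O(\varepsilon^2)\quad\text{in }C^m.
\]
Put
\[
 A=\re\sum_je^{i\kappa\omega\cdot x_j}\sum_{k=0}^{n+2}i^k\kappa^{-k-2}b_k^{(j)},\qquad
 g=(-\Delta+V_\kappa)(\psi+\tau\varepsilon A).
\]
Then $g=\tau\varepsilon\cL A-(V-V_\kappa)(\psi+\tau\varepsilon A)$. By \eqref{wkb}, on a fixed ball $B$ about $\bx_0$,
\[
 \|g\|_\infty=O(\varepsilon\kappa^{-n-3}),\qquad\|g\|_{C^m}=O(\varepsilon\kappa^m).
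\]
The $V_\kappa$ are bounded in $C^m$. So if $B$ is small, the problem $(-\Delta+V_\kappa)r=-g$, $r|_{\p B}=0$, has a real solution with $\|r\|_\infty\le C\|g\|_\infty$. The function $\psi_\kappa=\psi+\tau\varepsilon A+r$ satisfies $(-\Delta+V_\kappa)\psi_\kappa=0$. Interior Schauder estimates give, on a smaller fixed ball,
\begin{equation}\label{close}
 \|\psi_\kappa-\psi\|_{C^m}=O(\varepsilon\kappa^m).
\end{equation}
By the choice of $n$, on $S$ we have
\begin{equation}\label{onS}
 \psi_\kappa=\tau\varepsilon\kappa^{-n-2}\Big(\sum_jb_n^{(j)}\cos\big(\kappa\,\omega\cdot x_j+\tfrac{n\pi}2\big)+O(\kappa^{-1})\Big).
\end{equation}

We use analytic regularity \cite[Section 7.5]{Ho} in its standard quantitative form. If $\Delta f=qf$ in the unit ball, and $q$ is holomorphic and bounded in the complex unit ball, then $f$ extends holomorphically to a complex ball of radius $c$, with $|f|\le C\|f\|_\infty$. Here $c$ and $C$ depend only on the dimension and on the bound for $q$. Rescale by $\delta=1/\log\kappa$ and use \eqref{lac}. We find that $\psi_\kappa$ is holomorphic and uniformly bounded in the complex ball of radius $c\delta$ about $\bx_0$. Put $\varrho=\kappa^{-1/4}$. By Cauchy's estimates and \eqref{close}, for $|\alpha|=m$ and complex $\bx$ with $|\bx-\bx_0|\le2\varrho$,
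\begin{equation}\label{cplx}
 D^\alpha\psi_\kappa(\bx)=D^\alpha\psi(\bx_0)+O(\varepsilon\kappa^m+\varrho\,\delta^{-m-1})=D^\alpha\psi(\bx_0)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: the critical value.}
Restrict all functions to the points $\bx_0+t\mathbf e+z$, with $z$ in the normal plane at $\bx_0$, and use $(t,z)$ as coordinates. This three-dimensional space meets $S$ transversally in a curve $z=z(t)$, with $z(0)=z'(0)=0$. By \eqref{lead} there is a pair $F$ of linear combinations of derivatives of $\psi$ of order $m-1$ such that
\[
 F(t,z(t))=0,\qquad D_zF(0,0)=I,\qquad D_tF(0,0)=0 .
\]
Let $F_\kappa$ be the same combinations of derivatives of $\psi_\kappa$. By \eqref{close} and \eqref{cplx}, for complex $|t|,|z|\le\varrho$,
\[
 F_\kappa(0,0)=o(\varrho),\qquad D_zF_\kappa=I+o(1),\qquad D_tF_\kappa=o(1).
\]
Hence $z\mapsto z-F_\kappa(t,z)$ is a contraction of the ball $|z|\le\varrho$. Its fixed point $z_\kappa(t)$ is holomorphic for $|t|<\varrho$. For real $t$ it is real, and
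\[
 |z_\kappa(t)-z(t)|\le2|F_\kappa(t,z(t))|=O(\varepsilon\kappa^m).
\]
The function
\[
 \Phi_\kappa(t)=\psi_\kappa(t,z_\kappa(t))
\]
is holomorphic and uniformly bounded for $|t|<\varrho$. Since $\nabla\psi=0$ on $S$, \eqref{close} gives $\nabla\psi_\kappa=O(\varepsilon\kappa^m)$ on the segment between $(t,z(t))$ and $(t,z_\kappa(t))$. So for real $t$, $\Phi_\kappa(t)$ differs from $\psi_\kappa(t,z(t))$ by $O(\varepsilon^2\kappa^{2m})$. By \eqref{onS},
\begin{equation}\label{Phi}
 \Phi_\kappa(t)=\tau\varepsilon\kappa^{-n-2}\Big(\sum_jB_j\cos\big(\kappa\vartheta_j(t)+\tfrac{n\pi}2\big)+o(1)\Big)
\end{equation}
uniformly for $-\varrho<t<\varrho$, with real phases satisfying $\vartheta_j'(t)=\theta_j+o(1)$.

\smallskip\noindent\emph{Step 3: counting zeros.}
Consider the bounded functions $s\mapsto\sum_jB_j\cos(\theta_js+\varphi_j)$ on $[0,L]$. As $L\to\infty$, their means tend to $0$ and their mean squares tend to $\frac12\sum_jB_j^2>0$, uniformly in the phases $\varphi_j$. So there are $L,c>0$ such that each of them takes a value above $c$ and a value below $-c$ on $[0,L]$.

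By \eqref{Phi}, every interval of length $L/\kappa$ in $(-\varrho,\varrho)$ therefore contains a zero of $\Phi_\kappa$, and also a point where $|\Phi_\kappa|\ge c'\varepsilon\kappa^{-n-2}$. Choose such a point $t_0$ with $|t_0|<\varrho/8$. The disc $|t-t_0|\le\varrho/4$ contains at least $c''\varrho\kappa=c''\kappa^{3/4}$ zeros. On the other hand, Jensen's formula in the disc $|t-t_0|\le\varrho/2$ bounds their number by
\[
 \log_2\big(C\kappa^{n+2}/\varepsilon\big)=O(\sqrt\kappa).
\]
This is a contradiction.
\end{proof}

\section{Hydrogenic states and coalescence points}\label{sec:atom}

\subsection{Non-interacting electrons}
Let $\cE_n$ be the real eigenspace of $-\Delta-2/|x|$ with eigenvalue $-1/n^2$. It has dimension $n^2$. Each $f\in\cE_n$ has the form
\begin{equation}\label{asy}
 f(ry)=r^{n-1}e^{-r/n}\big(Y_f(y)+O(1/r)\big),\qquad y\in\mathbb S^2,
\end{equation}
where the bracket is a polynomial in $1/r$. The map $f\mapsto Y_f$ is a bijection onto the span of the spherical harmonics of degree less than $n$.

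Write $M=1^2+\dots+(n-1)^2+s$ with $1\le s\le n^2$. The elements of $\cF_M$ are the exterior products of the determinant of $\cE_1\oplus\dots\oplus\cE_{n-1}$ with elements of $\bigwedge^s\cE_n$. For $\Phi\in\cF_M$, \eqref{asy} shows that
\begin{equation}\label{contr}
 \iota_y\Phi=\lim_{r\to\infty}r^{1-n}e^{r/n}\,\Phi(\,\cdot\,,ry)\in\cF_{M-1}.
\end{equation}
The convergence takes place in a finite-dimensional space. If $\Phi\ne0$, then $\iota_y\Phi\ne0$ for some $y$.

The space $\cE_1$ is spanned by $e^{-|x|}$. Dividing a basis of $\cE_2$ by it gives the map
\[
 g(x)=e^{|x|/2}\,(2-|x|,\,x)\in\R^4 .
\]

\begin{lemma}\label{lem:g}
If $\Theta$ is a non-zero bilinear form on $\R^4$, then $\Theta(Dg(x)a,Dg(x)b)\ne0$ for some $x\ne0$ and some $a,b\in\R^3$.
\end{lemma}

\begin{proof}
We have $e^{-|x|/2}Dg(x)a=(-\frac12x\cdot a,\ a+O(|x|))$. Suppose that the expression vanishes identically, and number the coordinates of $\R^4$ from $0$ to $3$. Letting $x\to0$ gives $\Theta_{ij}=0$ for $i,j\ge1$. The terms of first order in $x$ then give
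\[
 (x\cdot a)\sum_{j\ge1}\Theta_{0j}b_j+(x\cdot b)\sum_{i\ge1}\Theta_{i0}a_i=0 .
\]
Taking $x=a\perp b$, and then $x=b\perp a$, gives $\Theta_{0j}=\Theta_{i0}=0$. Finally $\Theta_{00}=0$.
\end{proof}

\begin{lemma}\label{lem:M}
If $\Nu,\Nd\ge2$ and $0\ne\psi_0\in\cF_{\Nu}\otimes\cF_{\Nd}$, then \eqref{M0} holds at some point with $x_1=\dots=x_4\ne0$ and no other coalescence.
\end{lemma}

\begin{proof}
Suppose not. By repeated use of \eqref{contr}, the same would fail for a non-zero element of $\cF_2\otimes\cF_2$. Such an element has the form
\[
 e^{-|x_1|-\dots-|x_4|}\,\Theta\big(g(x_1)-g(x_2),\,g(x_3)-g(x_4)\big)
\]
with $\Theta\ne0$. This contradicts Lemma~\ref{lem:g}.
\end{proof}

\begin{prop}\label{prop:hyd}
For $M\ge2$, every nodal domain of a non-zero $\Phi\in\cF_M$ is invariant under $A_M$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:tile} it suffices to find one such domain. We use induction on $M$; the case $M=2$ is trivial.

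We shall use the following observation. Place three electrons at the vertices of an equilateral triangle with centre $x\ne0$ and area $\delta^2/2$, in the plane spanned by orthonormal vectors $a,b$. By antisymmetry and Taylor's formula,
\begin{equation}\label{tri}
 \Phi=\delta^2\big(J+O(\delta)\big),
\end{equation}
uniformly under rotations of the triangle in its plane. Here $J$ is obtained by differentiating $\Phi$ in the second of these electrons along $a$ and in the third along $b$, and then placing all three at $x$. It is a function of the other electrons. Where $J\ne0$, rotation of a small triangle by $2\pi/3$ realizes a $3$-cycle within a nodal domain.

\smallskip\noindent\emph{The case $M=3$.} Here
\[
 \Phi=e^{-|x_1|-|x_2|-|x_3|}\,\Theta\big(g(x_2)-g(x_1),\,g(x_3)-g(x_1)\big)
\]
with a non-zero alternating form $\Theta$. By Lemma~\ref{lem:g}, $J\ne0$ for some $x,a,b$.

\smallskip\noindent\emph{The case $M\ge4$, $s\ge2$.} Choose $y,y'$ and $\bx'\in\R^{3M-6}$ such that $\iota_y\iota_{y'}\Phi(\bx')\ne0$. By \eqref{asy}, $\Phi(\bx',ry,r'y')$, divided by the two radial factors, tends to this value as $r,r'\to\infty$ independently. So for a large $r_0$ the points $(\bx',ry,r'y')$ with $r,r'\ge r_0$ lie in one nodal domain $D$, and $\iota_{y'}\Phi(\bx',r_0y)\ne0$.

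By the induction hypothesis, $(\bx',r_0y)$ can be joined to each of its even permutations by a path on which $\iota_{y'}\Phi\ne0$. Taking $r'$ large, we see that $G(D)$ contains all even permutations fixing $M$. In the same way it contains those fixing $M-1$. Since $M\ge4$, these generate $A_M$.

\smallskip\noindent\emph{The case $M\ge4$, $s=1$.} Now $n\ge3$ and $M\ge6$. By \eqref{contr}, induction and persistence, some $G(D)$ contains all even permutations fixing $M$. If it also moves $M$, it is transitive and so equals $A_M$. As the stabilizers are conjugate, it thus suffices to find a stabilizer that fixes no index.

The function $\Phi$ is the determinant of $\mathcal W=\cE_1\oplus\dots\oplus\cE_{n-1}\oplus\R f$ for some $0\ne f\in\cE_n$. Let $\phi(x)\in\mathcal W^*$ be evaluation at $x$, and let $f^*\in\mathcal W^*$ be the coordinate along $f$. Let $\ell(y)\in\mathcal W^*$ be the functional $h\mapsto Y_h(y)/Y_f(y)$ on $\cE_{n-1}$, extended by zero on the other summands. Where $Y_f(y)\ne0$, \eqref{asy} gives
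\[
 \frac{\phi(ry)}{f(ry)}=f^*+r^{-1}e^{-\gamma r}\big(\ell(y)+o(1)\big),\qquad\gamma=\frac1{n-1}-\frac1n .
\]
This expansion may be differentiated in $r$ and $y$. Let $\p_e$ be the derivative along a unit tangent vector $e$ of $\mathbb S^2$ at $y$. Then, as $r\to\infty$,
\[
 \phi\wedge\p_r\phi\wedge\p_e\phi=-\gamma f^3r^{-2}e^{-2\gamma r}\big(f^*\wedge\ell\wedge\p_e\ell+o(1)\big).
\]
Since $n-1\ge2$, the $Y_h$ include the constants and the linear functions, so $\ell\wedge\p_e\ell\ne0$.

Apply \eqref{tri} with $x=ry$, $a=y$, $b=e$. We have shown that a multiple of $J$ converges, as $r\to\infty$, to the contraction of $\Phi$ with $f^*\wedge\ell\wedge\p_e\ell$. This is a non-zero element of $\cF_{M-3}$. Apply the induction hypothesis to it, then take $r$ large and $\delta$ small. We obtain a nodal domain of $\Phi$ invariant under $A_{M-3}\times A_3$. Since $M-3\ge3$, this group fixes no index.
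\end{proof}

\subsection{The four-electron cusp}
Write $x_{ij}=x_i-x_j$ and $W=\sum_{i<j\le4}|x_{ij}|^{-1}$. Part (a) below and the expansion used in its proof are of the type obtained in \cite{HH,HHS}. We include the argument because we need uniform constants.

\begin{prop}\label{prop:four}
Let $B$ be a ball centred at a point $\bx_*$ with $x_1=\dots=x_4$. Let $\psi$ be real, bounded, continuous, and antisymmetric under $(12)$ and $(34)$. Suppose that $\Delta\psi=(\lambda W+V')\psi$ in $B$, with $V'$ bounded.
\begin{enumerate}
\item[\rm(a)] There is a real $3\times3$ matrix $\mathsf M$ such that $|\psi(\bx)-x_{12}\cdot\mathsf Mx_{34}|\le C|\bx-\bx_*|^{5/2}$. The constant depends only on $B$ and on bounds for $\psi$, $\lambda$ and $V'$.
\item[\rm(b)] If $\lambda\ne0$ and $\mathsf M\ne0$, then some component of $\{\psi\ne0\}$ is invariant under $(12)(34)$.
\end{enumerate}
\end{prop}

\begin{proof}
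Translate $\bx_*$ to the origin; this does not change $W$. Note that $1\le C|\bx|W$. We use the following standard fact. Let $\gamma\in\{\frac12,\frac32,\dots\}$, and let $f$ be bounded and continuous with $|\Delta f|\le A|\bx|^{\gamma-1}W$ in $B$. Then there is a unique harmonic polynomial $h$ of degree less than $\gamma$ such that
\begin{equation}\label{bers}
 |f-h|\le C(A+\|f\|_\infty)|\bx|^\gamma .
\end{equation}
To see this, subtract from the Newton kernel its Taylor polynomial in $\bx$ of degree $\lfloor\gamma\rfloor$, and integrate the result against $\Delta f(\by)$. For $|\by|>2|\bx|$ use the Taylor remainder, and for $|\by|<2|\bx|$ estimate the terms separately. Since $W$ is homogeneous of degree $-1$ and in the Kato class, both parts are $O(A|\bx|^\gamma)$. The difference between $f$ and this integral is harmonic, and \eqref{bers} follows from its Taylor expansion.

Apply \eqref{bers} to $\psi$ with $\gamma=\frac12,\frac32,\frac52$ in turn. The polynomial $h$ inherits both antisymmetries. So it vanishes in the first two steps, and in the third it has the form $P=x_{12}\cdot\mathsf Mx_{34}$. This proves (a).

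For (b), let $\sigma=(12)(34)$, which changes the signs of $x_{12}$ and $x_{34}$. Suppose first that $\mathsf M$ has rank at least two. Let $a_1,b_1$ and $a_2,b_2$ be pairs of singular vectors with positive singular values. Keep the centres of the two pairs and the other electrons at $0$, and take
\[
 x_{12}=a_1\cos t+a_2\sin t,\qquad x_{34}=b_1\cos t+b_2\sin t,\qquad 0\le t\le\pi .
\]
This path joins a point to its image under $\sigma$, and $P>0$ on it. By (a), $\psi>0$ on a small multiple of it.

Now let $\mathsf M$ have rank one. Then $P=\alpha\beta$, where $\alpha=a\cdot x_{12}$, $\beta=b\cdot x_{34}$ and $a,b\ne0$. We compute the next term. With $z=x_{13}$, put
\[
 T=\frac{\alpha\beta}4+\frac{\alpha\,(b\cdot z)-\beta\,(a\cdot z)}{16}-\frac{(a\cdot z)(b\cdot z)}{48}-\frac{(a\cdot b)|z|^2}{144}.
\]
Direct differentiation gives
\[
 4T+2z\cdot(\nabla_1-\nabla_3)T=P-\tfrac1{12}(a\cdot b)|z|^2,\qquad\Delta T=\tfrac1{12}\,a\cdot b .
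\]
So $Q=|z|T$ satisfies $\Delta Q=P/|x_{13}|$. Also $\Delta(|x_{12}|P)=8P/|x_{12}|$, and likewise for $x_{34}$. Hence
\[
 P_1=\tfrac18\big(|x_{12}|+|x_{34}|\big)P+Q-Q\circ(12)-Q\circ(34)+Q\circ\sigma
\]
satisfies $\Delta P_1=WP$. It is homogeneous of degree three, and even under $\bx\mapsto-\bx$. By (a),
\[
 \Delta(\psi-\lambda P_1)=\lambda W(\psi-P)+V'\psi=O(|\bx|^{5/2}W).
\]
So \eqref{bers} with $\gamma=\frac72$ gives
\begin{equation}\label{third}
 \psi=P+(\lambda P_1+h_3)+O(|\bx|^{7/2}),
\end{equation}
where $h_3$ is a homogeneous cubic polynomial.

On the subspace $\Pi=\{\alpha=\beta=0\}$,
\[
 P_1=-\tfrac1{144}\big(F(x_{13})-F(x_{23})-F(x_{14})+F(x_{24})\big),
\]
where
\[
 F(z)=|z|\big(3(a\cdot z)(b\cdot z)+(a\cdot b)|z|^2\big).
\]
The quadratic form in the bracket is non-zero: its trace is $6\,a\cdot b$, and if $a\cdot b=0$ it equals $3(a\cdot z)(b\cdot z)$. So $F$ is not smooth at $0$. Fix distinct non-zero vectors $x_{12}\perp a$ and $x_{34}\perp b$, and let $x_{13}$ vary near $0$. Then only the first of the four terms is non-smooth. Hence $P_1\not\equiv0$ on $\Pi$.

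Since $P_1$ is even and $h_3$ is odd, $\lambda P_1+h_3$ does not vanish identically on $\Pi$. It changes sign under $(12)$, which preserves $\Pi$. So it is positive at some $\bx^\circ\in\Pi$.

The permutation $\sigma$ exchanges the convex sets $\{\alpha>0,\beta>0\}$ and $\{\alpha<0,\beta<0\}$, and $\bx^\circ$ lies in the closure of both. Join a point of the first set to $\bx^\circ$ by a segment, and $\bx^\circ$ to the image of that point under $\sigma$ by another. On this path $P>0$ except at $\bx^\circ$, and near $\bx^\circ$ we have $\lambda P_1+h_3>0$. By \eqref{third}, $\psi>0$ on a small multiple of the path. This proves (b).
\end{proof}

\end{document}
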